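\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathbf 1_{\mathcal G}}
\newcommand{\B}{\mathbf 1_{\mathcal B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Breakdown for the free surface primitive equations]
{Finite time breakdown for the viscous primitive equations with a free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a rigid lid, the viscous primitive equations of the ocean are globally
well-posed for large data. We prove that this is false when the lid is replaced by
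a free surface, for all positive values of the two viscosities and of gravity.
In two dimensions, there are smooth data with an exactly flat surface for which no
global classical solution exists. For another family of smooth data, of small
amplitude but large slope, we describe the singularity: the velocity stays
Lipschitz, the slope of the surface grows like $(T^*-t)^{-1}$, and the second
derivatives of the velocity become unbounded inside the fluid. In three dimensions,
global existence fails on an $L^2$-open set of data, also with rotation and a
no-slip bottom. The proofs use a weighted relative energy that includes the region
above the fluid, and two auxiliary functions that remove the slope of the surface
from the equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The primitive equations describe large scale motions of the ocean and the
atmosphere, see Pedlosky \cite{Ped}. They arise from the Navier--Stokes equations
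when the vertical momentum equation is replaced by the hydrostatic balance. Most of
their mathematical theory treats the sea surface as a rigid lid. Here we let the
surface move.

Let $\T=\mathbb R/2\pi\mathbb Z$. A fluid of constant density occupies
$\Omega_t=\{(x,z):x\in\T^2,\ 0<z<h(x,t)\}$, and its pressure is $p=g(h-z)$. The
horizontal velocity $v$ and the vertical velocity $w$ satisfy
\begin{gather}
\partial_tv+(v\cdot\nabla_H)v+w\partial_zv+g\nabla_Hh+f_0v^\perp
-\mu\Delta_Hv-\nu\partial_z^2v=0,\label{1.1}\\
\nabla_H\cdot v+\partial_zw=0,\label{1.2}
\end{gather}
with the kinematic and stress-free boundary conditions
\begin{gather}
\partial_th+v\cdot\nabla_Hh=w,\qquad
\nu\partial_zv=\mu(\nabla_Hh\cdot\nabla_H)v\qquad\text{on }z=h,\label{1.3}\\
w=0,\qquad\partial_zv=0\qquad\text{on }z=0.\label{1.4}
\end{gather}
Here $\mu,\nu,g>0$, $f_0$ is the Coriolis parameter, and $\nabla_H$, $\Delta_H$ act
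on $x$.

For the rigid lid model, global weak solutions go back to Lions--Temam--Wang
\cite{LTW}. Cao--Titi \cite{CT} proved that strong solutions exist globally for
data of any size; see also Kobelkov \cite{Kob}, Kukavica--Ziane \cite{KZ} and
Hieber--Kashiwabara \cite{HK}. Cao--Li--Titi \cite{CLT1,CLT2} showed that the
vertical viscosity is not needed for this. Without any viscosity, smooth solutions
can blow up, see Cao et al.\ \cite{CINT} and Wong \cite{Wong}.

Much less is known with a free surface. For viscous models of this type,
Honda--Tani \cite{HT} obtained local strong solutions, and Li--Liang \cite{LL}
obtained global solutions near equilibrium. Ignatova--Kukavica--Ziane \cite{IKZ}
treated the inviscid problem locally in time. The depth-averaged counterpart in one
horizontal variable, the viscous shallow water system, is globally regular for
large data, see Haspot \cite{Has} and Constantin et al.\ \cite{CDNP}. It is
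therefore natural to ask whether the theorem of Cao and Titi extends to
\eqref{1.1}--\eqref{1.4}. To our knowledge this has been open, even in two
dimensions. We show that the answer is negative.

The closest singularity results that we know concern non-hydrostatic flows: the
turning waves of Castro et al.\ \cite{CCFGL}, and the splash singularities for the
Navier--Stokes equations of Castro et al.\ \cite{CCFGG} and Coutand--Shkoller
\cite{CS}. In those problems a wave can turn over and remain smooth. In the
hydrostatic model it cannot, since the slope of the surface is a force acting on
the whole water column.

If $f_0=0$, $v=(u,0)$ and nothing depends on $x_2$, we write $x=x_1$ and obtain the
two-dimensional system
\begin{equation}\label{2D}
\begin{cases}
u_t+uu_x+wu_z+gh_x=\mu u_{xx}+\nu u_{zz},\quad w=-\int_0^zu_x\,dz',&0<z<h,\\
h_t+uh_x=w,\quad \nu u_z=\mu h_xu_x,&z=h,\\
u_z=0,&z=0.
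\end{cases}
\end{equation}

We write $\nabla$ for the full spatial gradient and $\mathbf n$ for the outer unit
normal. For a function $F$ on a subset of space-time, $\|F\|_{(0)}$ is the
H\"older norm of exponent $\frac12$ for the distance
$|x-x'|+|z-z'|+|t-t'|^{1/2}$. The norm $\|F\|_{(1)}$ is the Lipschitz norm for
this distance plus $\|\nabla F\|_{(0)}$.

\begin{definition}
A \emph{classical solution} on $[0,\mathcal T]$ is a pair $(h,v)$ such that $h$ is
positive and $C^1$, $v$ and $\nabla v$ are continuous on the closure of the
space-time domain, $\partial_tv$ and $\nabla^2v$ are continuous in its interior,
and the equations and boundary conditions hold pointwise. A classical solution of
\eqref{2D} is \emph{regular} if $\|h\|_{(1)}+\|u\|_{(1)}<\infty$. A solution on
$[0,T^*)$ is \emph{maximal regular} if it is regular on compact subintervals and
has no extension with this property.
\end{definition}

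Smooth data that satisfy the stress-free conditions have a maximal regular
solution, and $T^*<\infty$ implies
\begin{equation}\label{blow}
\limsup_{t\to T^*}\big(\|h\|_{C^{1,1/2}}+\|1/h\|_\infty+\|u\|_{C^{1,1/2}}\big)=\infty;
\end{equation}
see Proposition \ref{local}. Our first result concerns an initially flat surface.

\begin{theorem}\label{thm1}
There are $T_0>0$ and $\mathcal U\in C^\infty(\T\times[0,1])$, independent of $z$
near $z=0$ and near $z=1$, with the following property. Let $\mu,\nu,g,H>0$. For
every sufficiently large integer $N$, system \eqref{2D} with the data
\[
h_0\equiv H,\qquad u_0(x,z)=\mu N\,\mathcal U(Nx,z/H)
\]
has no classical solution on $[0,T_0/(\mu N^2)]$. In particular, every maximal
regular solution with these data has a finite lifespan and satisfies \eqref{blow}.
\end{theorem}

The second result identifies the singularity for a different family of data.

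\begin{theorem}\label{thm2}
Let $\mu,\nu,g,H,\delta_0>0$. There are smooth data for \eqref{2D}, satisfying the
stress-free conditions and $\|h_0-H\|_\infty+\|u_0\|_{C^1}\le\delta_0$, for which
every maximal regular solution has $T^*\le\delta_0$ and the following properties.

(i) $u$, $\nabla u$ and $w$ are bounded, and $H/2<h<2H$, up to time $T^*$.

(ii) $c(T^*-t)^{-1}\le\|h_x(t)\|_\infty\le C(T^*-t)^{-1}$ for some $c,C>0$.

(iii) There is $x_*\in\T$ such that, for all $z\in(0,H/2)$ and $r>0$,
\[
\sup_{|x-x_*|<r}|u_{xx}(x,z,t)|\to\infty\qquad\text{as }t\to T^*.
\]
\end{theorem}

The last result is three-dimensional. Fix a smooth function $\mathsf u$ with
$\mathsf u=0$ on $(-\infty,\frac98]$ and $\mathsf u=1$ on $[\frac54,\infty)$.

\begin{theorem}\label{thm3}
There is $\delta>0$ with the following property. Let $\mu,\nu,g,H>0$ and
$f_0\in\mathbb R$. If the integer $n$ is sufficiently large and
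\[
\Big\|\frac{h_0}H-1-\frac12\cos nx_1\Big\|_{L^2(\T^2)}
+H^{-1/2}\Big\|\frac{v_0}{\mu n}-\mathsf u\Big(\frac zH\Big)e_1\Big\|_{L^2(\Omega_0)}
\le\delta,
\]
then \eqref{1.1}--\eqref{1.4} has no classical solution on $[0,\pi/(\mu n^2)]$ with
data $(h_0,v_0)$. The same holds if \eqref{1.4} is replaced by $v=0$, $w=0$.
\end{theorem}

\begin{remark}
(i) The set of data in Theorem \ref{thm3} contains smooth data that satisfy the
stress conditions: it suffices to cut off the velocity near the boundary.

(ii) We neither prove nor use uniqueness. The theorems apply to every solution
with the given data.

(iii) In Theorem \ref{thm1} the initial velocity is large, and we do not determine
which term in \eqref{blow} is unbounded. In Theorems \ref{thm2} and \ref{thm3} the
initial slope is large. So there is no conflict with the small data theory.
\end{remark}

The main difficulty in Theorem \ref{thm1} is that nothing is known about the shape
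of the surface. A deep flow raises a thin, moving top layer into crests, and the
tips of the crests then slide over the troughs. We follow this process with a
relative energy in the sense of Dafermos \cite{Daf}, renormalized as in
DiPerna--Lions \cite{DL}. However, the energy does not rule out thin cracks that
reach into the deep flow and release its viscous stress. We choose the deep flow to
be compressive in the region that matters. The contribution of the cracks is then,
up to controlled terms, the time derivative of a weighted volume of the region above
the fluid, and it has a favorable sign. A vertical weight, adapted to Hardy's
inequality, keeps the energy of the top layer from affecting the deep flow.

Theorem \ref{thm2} requires estimates that do not depend on the slope. For
$\mu=\nu=1$ we use the auxiliary functions $V=u-g\Phi$ and $h+M$, where $\Phi$ and
$M$ are horizontal primitives of the depth and of the discharge. The first is a
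free surface version of the auxiliary velocity of \cite{CLT2}, which absorbs a
hydrostatic pressure gradient into the viscous term. The second follows the use of
the effective viscous flux by Kazhikhov--Shelukhin \cite{KS} and Hoff \cite{Hoff}.
Starting from an almost vertical surface is an idea from \cite{CCFGL}.

Section \ref{sec2} contains some identities and a linear estimate. Sections
\ref{sec3} and \ref{sec4} contain the a priori estimates for flat and for steep
data. The theorems are proved in Section \ref{sec5}, and local existence in
Appendix \ref{app}.

\section{Preliminaries}\label{sec2}

We write $\overline F$ for the mean of $F$ in the horizontal variables, and
$\la F\ra=\overline{\int_0^hF\,dz}$. The material derivative is
$D_t=\partial_t+v\cdot\nabla_H+w\partial_z$.

\begin{lemma}\label{identity}
Let $(h,v)$ be a classical solution, and let $\Theta(x,z,t,r)$ be smooth and
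periodic in $x$. Put $\theta=\Theta_r(x,z,t,v(x,z,t))$. In the no-slip case assume
that $\theta=0$ on $z=0$. Then
\begin{align*}
\frac d{dt}\la\Theta\ra={}&\la\Theta_t+v\cdot\Theta_x+w\Theta_z-f_0v^\perp\cdot\theta\ra\\
&-\la\mu\nabla_Hv:\nabla_H\theta+\nu\partial_zv\cdot\partial_z\theta
-p\nabla_H\cdot\theta\ra,
\end{align*}
where $\Theta$ and its partial derivatives are evaluated at $r=v$. Moreover,
$\overline h$ is constant and
$\la p\nabla_H\cdot v\ra=-\frac g2\frac d{dt}\overline{h^2}$.
\end{lemma}

\begin{proof}
Multiply \eqref{1.1} by $\theta$, and integrate by parts over
$\{\sigma<z<h-\sigma\}$ and over a time interval. The boundary terms vanish as
$\sigma\to0$, by the boundary conditions and because $p=0$ on $z=h$. The last
statements follow from $\partial_th+\nabla_H\cdot\int_0^hv\,dz=0$.
\end{proof}

In the rest of this section $\mu=\nu=1$. Rescaling $z$, $t$ and the unknowns reduces
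\eqref{2D} to this case, with a different $g>0$. Define
\[
U=u|_{z=h},\qquad W=w|_{z=h},\qquad m=\int_0^hu\,dz,\qquad
P=\int_0^hu^2dz+\frac g2h^2 .
\]
Then $W=Uh_x-m_x$, so the kinematic condition is equivalent to $h_t+m_x=0$.
Integrating the first equation of \eqref{2D} in $z$, and using only the stress-free
conditions, we find in the sense of distributions
\begin{equation}\label{meq}
m_t+(W+P)_x=U(h_t+m_x).
\end{equation}

We shall use the following result of Lieberman \cite{Lie1,Lie2}. On
$\T\times(0,1)\times(0,\mathcal T)$, $\mathcal T\le1$, consider
\[
V_t-\operatorname{div}(A\nabla V+F)=b\cdot\nabla V+f,\qquad
(A\nabla V+F)\cdot\mathbf n=0,\qquad V(0)=V_0 .
\]
Assume that $A$ is uniformly elliptic, $\|A\|_{(0)}+\|F\|_{(0)}<\infty$,
$b,f\in L^\infty$, and that $V_0\in C^{1,1/2}$ satisfies the boundary condition.
Then there is a unique weak solution, and
\begin{equation}\label{lin}
\|V\|_{(1)}\le C\big(\|V_0\|_{C^{1,1/2}}+\|F\|_{(0)}+\|f\|_\infty\big),
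\end{equation}
where $C$ depends only on the ellipticity, $\|A\|_{(0)}$ and $\|b\|_\infty$.

\begin{lemma}\label{moving}
Let $j\in\{0,1\}$, $\mathcal T\le1$, and let $k>0$ on $\T\times[0,\mathcal T]$
satisfy
\[
\|1/k\|_\infty+\|k_t\|_\infty+\sup_t\|k(t)\|_{C^{1,1/2}}\le R .
\]
Then the above result holds, with $A=I$, $b=0$ and $C=C(R)$, on the moving domain
$\{0<z<k(x-jz,t)\}$.
\end{lemma}

\begin{proof}
By interpolation, the spatial derivative of $k$ is $\frac13$-H\"older in $t$, so
$\|k\|_{(1)}\le C(R)$. With $\xi=x-jz$, set
\[
\Psi(x,z,t)=\Big(\frac1{\overline k(t)}\int_0^\xi k(\xi',t)\,d\xi',\
\frac z{k(\xi,t)}\Big).
\]
This maps the domain onto $\T\times(0,1)$. It is bi-Lipschitz in space-time,
$\|\nabla\Psi\|_{(0)}\le C(R)$, and its Jacobian $1/\overline k(t)$ does not depend
on $(x,z)$. So the transformed problem has the above form, with
$A=\nabla\Psi\nabla\Psi^{T}$, $b=-\Psi_t$, and $\nabla\Psi F$ in place of $F$.
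\end{proof}

\section{A priori estimates for an initially flat surface}\label{sec3}

For an integer $n$, we use the new variables $nx$, $z/H$, $\mu n^2t$, and the new
unknowns $h/H$, $v/(\mu n)$. The equations keep their form. The horizontal period
becomes $2\pi n$, and $(\mu,\nu,g,f_0)$ is replaced by
\begin{equation}\label{scaled}
\Big(1,\ \nu_n=\frac\nu{\mu n^2H^2},\ g_n=\frac{gH}{\mu^2n^2},\
f_n=\frac{f_0}{\mu n^2}\Big).
\end{equation}
In this section we consider the rescaled system \eqref{2D}.

We choose three small numbers in this order: $\lambda\in(0,\frac14)$, then $\e$,
then $a$. They do not depend on $\mu,\nu,g,H$. Put $T=\pi/\e$ and
$\Lambda=\lceil a^{-1/4}\rceil$. Finally $n=\Lambda N$ tends to infinity. The
constants $c,C$ are absolute, and $C_\lambda$ depends only on $\lambda$. The symbol
$o(1)$ denotes a quantity that tends to zero as $a\to0$, for fixed $\lambda,\e$,
uniformly in $n$ and $t\le T$. A function of $t$ is \emph{negligible} if it tends to
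zero in $L^1(0,T)$ as $n\to\infty$, for fixed $\lambda,\e,a$.

The reference flow is
\begin{gather*}
\tilde u=-a(2\ell+e^{-t}\sin x),\qquad
\ell=\Lambda e^{-t/\Lambda^2}\sin(x/\Lambda),\\
\tilde w=azS,\qquad S=2\ell_x+e^{-t}\cos x .
\end{gather*}
It is divergence free, and $\tilde u_t=\tilde u_{xx}$, $\tilde u_x=-aS$,
$|S|\le3$, $|\tilde u|\le Ca^{3/4}\le\e/2$. Let $\tau$ be smooth, with
$0\le\tau\le1$, $\tau=0$ on $(-\infty,-3]$ and $\tau=1$ on $[-2,\infty)$. The data
are
\begin{equation}\label{data}
h_0=1,\qquad u_0=\tilde u(x,0)+\e\,\tau\Big(\frac{z-1}{\lambda a}\Big).
\end{equation}
\emph{Throughout this section we assume that a classical solution with these data
exists on $[0,T]$ for infinitely many $N$}, and $n\to\infty$ along this sequence.
We write
\[
q=u-\tilde u,\qquad w_q=w-\tilde w=-\int_0^zq_x\,dz'.
\]
Lemma \ref{identity} and Hardy's inequality give $\la1\ra=1$ and
\begin{equation}\label{energy}
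\sup_{t\le T}\big(\la u^2\ra+g_n\overline{h^2}\big)
+\int_0^T\la u_x^2+\nu_nu_z^2+w^2/z^2\ra\,dt\le C .
\end{equation}

\subsection{A priori estimate on the set of large velocity}
Gravity destroys the maximum principle for $u$. The next proposition replaces it.
Let $\mathcal B=\{|u|>2\e\}$, and let $\mathcal G$ be its complement.

\begin{proposition}\label{bad}
As $n\to\infty$, $\sup_{t\le T}\la(1+z)^{-2}\B(1+|u|)\ra\to0$. For every $R$, the
following quantities are negligible:
\begin{gather*}
\la(1+z)^{-2}\B(|u_x|+|w|/z)\ra,\qquad
\la(1+z)^{-2}\B\mathbf 1_{|u|\le R}(u_x^2+\nu_nu_z^2)\ra,\\
\la(1+z)^{-2}(p^2+|p|+|pu_x|+\nu_n|u_z|)\ra .
\end{gather*}
\end{proposition}

\begin{proof}
The last one is negligible by \eqref{energy}, because
$\la(1+z)^{-2}p^2\ra\le g_n^2\overline{h^2}\le Cg_n$.

Fix $R>1$. Let $\beta_1$ be smooth, even and convex, with $\beta_1=0$ on
$[0,\frac32\e]$, $\beta_1''\ge1$ on $[\frac74\e,R]$, and $\beta_1''$ compactly
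supported. Then $\beta_1(u_0)=0$. For any $\eta>0$ there is a compactly supported
cutoff $\chi(z)$ with $\chi=1$ on $[0,R]$ and $|\chi'|\le\eta/z$. Lemma
\ref{identity} with $\Theta=\chi(z)\beta_1(r)$ gives
\[
\frac d{dt}\la\chi\beta_1(u)\ra+\frac12\la\chi\beta_1''(u)(u_x^2+\nu_nu_z^2)\ra
\le K\big(\eta\la|u||w|/z\ra+\la\chi p^2\ra+\nu_n\la|u_z|\ra\big),
\]
where $K$ is independent of $n$ and $\eta\le1$. Integrate in time, use
\eqref{energy}, and let $n\to\infty$ and then $\eta\to0$. We obtain
\[
\sup_{t\le T}\la\mathbf 1_{z\le R}\B\ra
+\int_0^T\la\mathbf 1_{z\le R}\B\mathbf 1_{|u|\le R}(u_x^2+\nu_nu_z^2)\ra\,dt\to0 .
\]
The weight is at most $R^{-2}$ for $z>R$, and $R$ is arbitrary. So the conclusions
follow from \eqref{energy} and the Cauchy--Schwarz inequality.
\end{proof}

Fix a smooth function $\beta\ge0$ with $\beta(r)=r^2/2$ for $|r|\le3\e$ and
$\beta'$ compactly supported. Set $w_1=-\int_0^z\G q_x\,dz'$. By Fubini's theorem,
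\begin{equation}\label{w1}
\la(1+z)^{-3}|w_q-w_1|\ra+\overline{(1+h)^{-2}|w_q-w_1|_{z=h}}
\le C\la(1+z)^{-2}\B|q_x|\ra ,
\end{equation}
which is negligible.

Below we apply Lemma \ref{identity} with $\Theta$ equal to $\varphi$,
$\varphi\beta(r-\tilde u)$ or $\varphi\beta(r-\e)$. The factor $\varphi(x,z,t)$ will
be independent of $n$, and
$|\varphi|+|\varphi_t|+|\varphi_x|+(1+z)|\varphi_z|$ will be $O((1+z)^{-2})$. By
Proposition \ref{bad} and \eqref{w1}, we may then do the following at a negligible
cost: restrict the integrals on the right-hand side to $\mathcal G$, replace $w_q$
by $w_1$, and drop the terms containing $p$ or $\nu_nu_z\varphi_z$. On $\mathcal G$
we have $|q|\le3\e$ and $|u-\e|\le3\e$, so $\beta$ is quadratic there.

\subsection{Weighted energy inequality}
We measure heights by
\[
\zeta=\frac{z-1}a-2\int_0^t\ell_x\,dt' .
\]
Then $|\zeta_x|\le2T/\Lambda$, $|z-1|\le a(|\zeta|+2T)$, and
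\begin{equation}\label{Dzeta}
D_t\zeta=e^{-t}\cos x+(z-1)S+u\zeta_x+w_q/a .
\end{equation}
Let $\rho(x)$ be the multiple of $\exp(\sqrt\Lambda\cos(x/\Lambda))$ with
$\overline\rho=1$. Then $|\rho'|\le\Lambda^{-1/2}\rho$. For small $a$ and $t\le T$,
\begin{equation}\label{sign}
S\ge\tfrac12\ \text{ if }\cos(x/\Lambda)\ge\tfrac78,\qquad
\rho\le Ce^{-\sqrt\Lambda/16}\le a^{10}\ \text{ otherwise}.
\end{equation}
The vertical weight is $J(\zeta)=(\sqrt{1+\zeta^2}-\zeta)^2$. It behaves like
$\zeta^2$ at $-\infty$ and like $\zeta^{-2}$ at $+\infty$, and
$J'=-2J/\sqrt{1+\zeta^2}$. With $I(\zeta)=\int_{-\infty}^\zeta J^{-1}$, one has
\begin{equation}\label{IJ}
I\asymp\frac{\sqrt{1+\zeta^2}}J,\qquad J^2I\asymp\int_\zeta^\infty J .
\end{equation}
Put $\omega=\rho(x)J(\zeta)$ and $d(x,t)=\int_0^h\G Jq_x^2\,dz$. The Cauchy--Schwarz
inequality, and Hardy's inequality in the variable $I$, give
\begin{equation}\label{hardy}
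|w_1|^2\le aI(\zeta)\,d,\qquad \int_0^h\frac{J'^2}{a^2J}\,w_1^2\,dz\le Cd .
\end{equation}
Define
\[
\mathcal E=\la\omega\beta(q)\ra,\qquad
\mathcal D=\la\G\omega q_x^2\ra=\overline{\rho d}.
\]

\begin{proposition}\label{weighted}
If $a$ is small and $n$ is large, then
\[
\sup_{t\le T}\mathcal E+\int_0^T\mathcal D\,dt\le C\e^2\lambda a .
\]
\end{proposition}

\begin{proof}
Let $\phi=aS\omega=-\tilde u_x\omega$. Apply Lemma \ref{identity} with
$\Theta=\omega\beta(r-\tilde u)$, and use $\tilde u_t=\tilde u_{xx}$. Up to
negligible terms,
\begin{equation}\label{E1}
\mathcal E'+\mathcal D\le\tfrac12\la\G q^2D_t\omega\ra-\la\G\omega_xqq_x\ra
+\la\G\phi q(q+\tilde u)\ra+\la(\phi q)_x\ra .
\end{equation}
The last term was originally $\la(\phi\beta'(q))_x\ra$. The two integrands agree on
$\mathcal G$, so the difference is negligible.

By \eqref{Dzeta}, on $\mathcal G$ we have
\[
|D_t\omega|\le(2e^{-t}+o(1))\omega+\rho|J'||w_q|/a,\qquad |\omega_x|\le o(1)\omega .
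\]
Since $|q|\le3\e$ there, \eqref{hardy} gives
$\la\G q^2\rho|J'||w_1|/a\ra\le C\e\mathcal E^{1/2}\mathcal D^{1/2}$. Also
$\int_0^\infty J\,dz\le Ca^{-2}$, and hence
\[
|\la\G\phi q\tilde u\ra|\le Ca^{7/4}\la\omega\ra^{1/2}\mathcal E^{1/2}
\le Ca^{1/4}\mathcal E+Ca^{5/4}.
\]
So, up to negligible terms, the first three terms on the right of \eqref{E1} are
at most
\begin{equation}\label{E2}
\tfrac14\mathcal D+C(e^{-t}+\e^2+o(1))\mathcal E+Ca^{5/4}.
\end{equation}

For the last term we introduce two integrals over the region above the fluid,
\[
\mathcal V=\overline{\int_h^\infty\phi\,dz},\qquad
\mathcal W=\overline{\int_h^\infty\omega\,dz}.
\]
By \eqref{sign}, $\mathcal V\ge\frac a2\mathcal W-Ca^5$. Also
$\mathcal V(0)\le Ca^2$. Let
$\tilde D=\partial_t+\tilde u\partial_x+\tilde w\partial_z$. The reference flow is
divergence free and $\phi\tilde w\to0$ as $z\to\infty$, so
\[
\overline{\int_h^\infty\tilde D\phi\,dz}
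=\mathcal V'+\overline{\phi\,(h_t+\tilde uh_x-\tilde w)|_{z=h}} .
\]
The kinematic condition says that $h_t+\tilde uh_x-\tilde w=w_q-qh_x$ on $z=h$.
Since $\la(\phi q)_x\ra=-\overline{\phi q|_{z=h}\,h_x}$, we obtain
\begin{equation}\label{void}
\la(\phi q)_x\ra=-\mathcal V'+\overline{\int_h^\infty\tilde D\phi\,dz}
-\overline{\phi w_q|_{z=h}} .
\end{equation}
We have $|\tilde D\phi|\le Ca(e^{-t}+o(1))\omega$. In the last term of \eqref{void}
we replace $w_q$ by $w_1$, using \eqref{w1}. By \eqref{hardy} and \eqref{IJ},
\[
\overline{|\phi w_1|_{z=h}}\le\tfrac14\mathcal D
+Ca^3\,\overline{\rho J^2I|_{z=h}}\le\tfrac14\mathcal D+Ca^2\mathcal W .
\]
Combining these bounds with \eqref{E1} and \eqref{E2}, we get, up to negligible
terms,
\[
(\mathcal E+\mathcal V)'+\tfrac12\mathcal D
\le C(e^{-t}+\e^2+o(1))(\mathcal E+a\mathcal W)+Ca^{5/4}.
\]
Here $\mathcal E+a\mathcal W\le2(\mathcal E+\mathcal V)+Ca^5$, and the integral of
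the coefficient over $(0,T)$ is bounded by an absolute constant. By \eqref{data},
$\mathcal E(0)\le C\e^2\lambda a$. Since $Ta^{5/4}=o(1)a$, the conclusion follows
from Gronwall's inequality.
\end{proof}

\subsection{A priori estimates near the surface}
Write $[F]=a^{-1}\la\rho F\ra$, and let $\mathbf 1_*$ be the indicator function of
$\mathcal G\cap\{|\zeta|\le5\}$. Note that $[\mathbf 1_{|\zeta|\le5}]\le10$.
Proposition \ref{weighted} and \eqref{hardy} imply
\begin{equation}\label{near}
\sup_{t\le T}[\mathbf 1_*u^2]\le C\e^2\lambda,\quad
\int_0^T[\mathbf 1_*u_x^2]\,dt\le C,\quad
\int_0^T\Big[\mathbf 1_*\frac{|w_1|}a\Big]dt\le C\sqrt\e .
\end{equation}
For functions of $(x,\zeta,t)$, put
$\mathsf D=\partial_t+u\partial_x+e^{-t}\cos x\,\partial_\zeta$. Let
$\varphi(x,\zeta,t)$ be smooth, $2\pi$-periodic in $x$, and supported in
$|\zeta|\le5$. By \eqref{Dzeta},
\begin{equation}\label{error}
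\rho^{-1}D_t(\rho\varphi)-\mathsf D\varphi
=u\varphi\rho'/\rho+\varphi_\zeta\big((z-1)S+u\zeta_x+w_q/a\big).
\end{equation}
On $\mathcal G$, all the terms on the right except the last are $o(1)$. Hence, by
Lemma \ref{identity} and \eqref{near}, for small $a$ and large $n$,
\begin{equation}\label{transport}
\Big|[\varphi](t)-[\varphi](0)-\int_0^t[\G\mathsf D\varphi]\,dt'\Big|
\le C\sqrt\e\,\sup(|\varphi|+|\varphi_\zeta|).
\end{equation}

We shall use two corrected heights,
\[
Y_1=\zeta-1+e^{-t},\qquad Y_2=\zeta+e^{-t}\cos x .
\]
They satisfy $Y_2-1\le Y_1\le Y_2+1$ and
\begin{equation}\label{DY}
\mathsf DY_1=e^{-t}(\cos x-1)\le0,\qquad \mathsf DY_2=-ue^{-t}\sin x .
\end{equation}
The next proposition shows that the tips of the crests keep the velocity $\e$.

\begin{proposition}\label{tip}
If $a$ is small and $n$ is large, then
\[
\sup_{t\le T}\big[\G\mathbf 1_{1-\lambda\le Y_2\le1}(u/\e-1)^2\big]
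\le C_\lambda\sqrt\e .
\]
\end{proposition}

\begin{proof}
Let $\chi_0\ge0$ be smooth, supported in $(0,4)$, and equal to $1$ on $[2,3]$. Then
$[\chi_0(Y_1)](0)=0$. Since $\mathsf DY_1$ is independent of $z$,
\[
[\mathsf D\chi_0(Y_1)]=\overline{\rho\,\mathsf DY_1\,\chi_0(Y_1|_{z=h})}\le0 .
\]
The part of this integral over $\mathcal B$ is negligible, so \eqref{transport}
gives
\begin{equation}\label{empty}
\sup_{t\le T}[\mathbf 1_{2\le Y_1\le3}]\le C\sqrt\e .
\end{equation}

Now let $\chi$ be smooth, supported in $[-2\lambda,3]$, equal to $1$ on
$[-\lambda,2]$, and nondecreasing on $(-\infty,2]$, with $\chi\ge0$. Let
$b(r)=\e^{-2}\beta(r-\e)$. On $\mathcal G$ we have
$b(u)=\frac12(u/\e-1)^2\le\frac92$ and $b''(u)>0$. By \eqref{data},
$[\chi(Y_1)b(u)](0)=o(1)$.

Apply Lemma \ref{identity} with $\Theta=\rho\chi(Y_1)b(r)$. On $\mathcal G$ the
terms containing $b''$ are nonpositive. The remaining horizontal viscous term
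contains the factor $\rho'\chi+\rho\chi'\zeta_x=o(1)\rho$, so its time integral is
$o(1)$ by \eqref{near}. The transport term is treated by \eqref{error} and
\eqref{near}, and
\[
b(u)\chi'(Y_1)\mathsf DY_1\le Ce^{-t}\mathbf 1_{2\le Y_1\le3}
\quad\text{on }\mathcal G
\]
by \eqref{DY}. Together with \eqref{empty}, this gives
$[\chi(Y_1)b(u)]\le C_\lambda\sqrt\e$ on $[0,T]$. Finally, $\chi(Y_1)=1$ when
$1-\lambda\le Y_2\le1$.
\end{proof}

\section{A priori estimates independent of the slope}\label{sec4}

In this section $\mu=\nu=1$, and $(h,u)$ is a regular solution of \eqref{2D} in the
original periodic setting.

\subsection{Equations for the auxiliary functions}
By \eqref{meq}, the means $\overline h$ and $\overline m$ are constant. Set
\begin{gather*}
\Phi=\int_0^x(h_0-\overline h)\,dx'-\int_0^tm\,dt',\qquad V=u-g\Phi,\\
M=\int_0^x(m_0-\overline m)\,dx'-\int_0^t(W+P)\,dt' .
\end{gather*}
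Then $\Phi_x=h-\overline h$ and $M_x=m-\overline m$. Let $F=g(z-\overline h)e_1$,
which is divergence free. Since $\Delta\Phi=h_x$, and $h=z$ on the surface,
\begin{equation}\label{Veq}
\begin{cases}
V_t-\operatorname{div}(\nabla V+F)=-uV_x-wV_z+g\big(m-u(h-\overline h)\big)
&\text{in }\Omega_t,\\
(\nabla V+F)\cdot\mathbf n=0&\text{on }\partial\Omega_t .
\end{cases}
\end{equation}
The slope $h_x$ does not appear on the right-hand side.

We describe the initial surface as
\begin{equation}\label{init}
\gamma_0(s)=(s+k_0(s),\,k_0(s)),\qquad s\in\T,\qquad k_0>0,\quad k_0'>-1 .
\end{equation}
Let $\gamma(s,t)=(X,Z)$ be the trajectory of the surface particle that starts from
$\gamma_0(s)$. Thus $X_t=U(X,t)$, $Z=h(X,t)$ and $Z_t=W(X,t)$. In particular,
\begin{equation}\label{pos}
X_s=(1+k_0')\exp\int_0^tU_x(X,t')\,dt'>0 .
\end{equation}
From the definition of $M$,
\[
\partial_t\big(Z+M(X,t)\big)=U(m-\overline m)-P .
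\]
Regard $U,m,P$ as functions of $(s,t)$. Differentiating in $s$, we obtain
\begin{equation}\label{curve}
X_s\big|_{t_1}^{t_2}=\int_{t_1}^{t_2}U_s\,dt,\qquad
\big(Z_s+(m-\overline m)X_s\big)\big|_{t_1}^{t_2}
=\int_{t_1}^{t_2}\big(U(m-\overline m)-P\big)_s\,dt .
\end{equation}

\subsection{Uniform a priori estimates}

\begin{proposition}\label{uniform}
Assume \eqref{init} and
\[
\|k_0\|_{C^{1,1/2}}+\|1/k_0\|_\infty+\|V(0)\|_{C^{1,1/2}(\overline{\Omega_0})}\le K,
\qquad K\ge1 .
\]
There are $T_1\in(0,1]$ and $C$, depending only on $K$ and $g$, such that every
regular solution on $[0,\mathcal T]$, $\mathcal T\le T_1$, satisfies
\[
\|V\|_{(1)}+\|X_t\|_{(1)}+\sup_t\|\gamma_s\|_{C^{1/2}}
+\|(u,\nabla u,w)\|_\infty\le C,
\]
as well as $\frac12\le X_s-Z_s\le\frac32$ and $Z\ge1/(2K)$.
\end{proposition}

\begin{proof}
We use a continuity argument. Suppose that, on $[0,t_0]$ with $t_0\le1$,
\begin{equation}\label{boot}
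\|\gamma(t)-\gamma_0\|_{C^{1,1/2}}\le\frac1{4K},\qquad \|V(t)\|_{C^1}\le K+1 .
\end{equation}
Below, $C$ depends only on $K$ and $g$. The bounds on $X_s-Z_s$ and $Z$ follow from
\eqref{boot}. Since $u=V+g\Phi$, $\Phi_t=-m$ and $\Phi_x=h-\overline h$, Gronwall's
inequality shows that $\Phi$ is bounded and Lipschitz in $(x,t)$. Hence
$u,\nabla u,w$ and $\gamma_t=(U,W)$ are bounded by $C$, and so is the right-hand
side of \eqref{Veq}.

The map $s\mapsto\xi=X-Z$ is a diffeomorphism of $\T$. Define $k$ by
$k(\xi(s,t),t)=Z(s,t)$. Then
\[
\Omega_t=\{0<z<k(x-z,t)\},\qquad k_\xi=Z_s/\xi_s,\qquad k_t=Z_t-k_\xi\xi_t .
\]
Lemma \ref{moving} with $j=1$ applies to \eqref{Veq} and gives
$\|V\|_{(1)}\le C$.

Next, let $\hat u(s,\sigma,t)=u(X,\sigma Z,t)$ for $0\le\sigma\le1$. Then
\[
\hat u_s=\big(V_x+g(Z-\overline h)\big)X_s+\sigma V_zZ_s .
\]
By interpolation $\|\gamma_s\|_{(0)}\le C$, so $\|\hat u\|_{(1)}\le C$. We have
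\[
U=\hat u|_{\sigma=1},\qquad m=Z\int_0^1\hat u\,d\sigma,\qquad
P=Z\int_0^1\hat u^2d\sigma+\frac g2Z^2 .
\]
Therefore $\|U\|_{(1)}+\|m\|_{(1)}+\|P\|_{(1)}\le C$ in the variables $(s,t)$. In
particular, $\|m(t_2)-m(t_1)\|_{C^{1/2}}\le C|t_2-t_1|^{1/4}$. Now \eqref{curve} and
the bound on $V$ give
\[
\|\gamma(t_2)-\gamma(t_1)\|_{C^{1,1/2}}\le C|t_2-t_1|^{1/4},\qquad
\|V(t)\|_{C^1}\le K+Ct^{1/4}.
\]
So both inequalities in \eqref{boot} are strict on $[0,t_0]$, provided that
$t_0\le T_1(K,g)$.

The left-hand sides in \eqref{boot} are continuous in $t$ for every regular
solution. For the first one, this follows from \eqref{curve} as above, with
constants that depend on the solution. Thus \eqref{boot} holds on $[0,\mathcal T]$,
and the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\mathcal U(x,z)=\Lambda u_0(\Lambda x,z)$, with $u_0$ as in \eqref{data}, and
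$T_0=T/\Lambda^2$. If the first assertion fails, then the standing assumption of
Section \ref{sec3} holds. We derive a contradiction.

\textbf{The tips move over the troughs.}
Let $\psi_1$ be a smooth $2\pi$-periodic function with values in $[0,1]$, equal to
$1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$ modulo $2\pi$. Let $\chi_1$ be
smooth, with values in $[0,1]$, supported in $(1-\lambda,1)$, and equal to $1$ on
$[1-\frac34\lambda,1-\frac14\lambda]$. Put
$\varphi_1=\psi_1(x-\e t)\chi_1(Y_2)$.

At $t=0$ the fluid occupies $\{Y_2<\cos x\}$. Since
$|\rho'|\le\Lambda^{-1/2}\rho$, the weight $\rho$ changes the mean of a bounded
$2\pi$-periodic function only by $o(1)$. Hence
$[\varphi_1](0)\ge c\lambda^{3/2}-o(1)$. By \eqref{DY},
\[
\mathsf D\varphi_1=(u-\e)\psi_1'\chi_1-ue^{-t}\sin x\,\psi_1\chi_1' .
\]
Proposition \ref{tip} and $\e T=\pi$ give
$\int_0^T[\G|\mathsf D\varphi_1|]\,dt\le C_\lambda\e^{1/4}$. By
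\eqref{transport}, $[\varphi_1](T)\ge c\lambda^{3/2}$ if $\e$ is small. Let
\[
E=\{x:\ |x-\pi|<1\ (\mathrm{mod}\ 2\pi),\ \ Y_2|_{z=h}>1-\lambda\ \text{ at }t=T\}.
\]
Since $\int\chi_1\le\lambda$, we conclude that
$\overline{\rho\mathbf 1_E}\ge c\sqrt\lambda$.

\textbf{Too little fluid arrives below them.}
Let $\psi_2$ be smooth and $2\pi$-periodic, equal to $1$ for $|x-\pi|\le1$, and
supported where $\cos x<0$. Let $\chi_2\ge0$ be smooth, supported in
$(0,\frac12)$, with $\int\chi_2=1$. Put $\varphi_2=\psi_2(x)^2\chi_2(Y_2)$. Then
$[\varphi_2](0)=0$. By \eqref{DY} and \eqref{near},
\[
[\G|\mathsf D\varphi_2|]\le C\e\sqrt\lambda\,[\varphi_2]^{1/2}+C\e e^{-t}.
\]
By \eqref{transport}, $y=\sup_{t\le T}[\varphi_2]$ satisfies
$y\le C\sqrt{\lambda y}+C\sqrt\e$. Hence $y\le C\lambda+C\sqrt\e$.

On the other hand, the surface is a graph. So, above each $x\in E$, the fluid at
time $T$ contains the whole interval $0<Y_2<\frac12$. This gives
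\[
c\sqrt\lambda\le\overline{\rho\mathbf 1_E}\le[\varphi_2](T)\le C\lambda+C\sqrt\e .
\]
The constants are absolute, so this is impossible if $\lambda$, and then $\e$, is
small. The last assertion of the theorem follows from Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\mu=\nu=1$.

\textbf{The data.}
Fix a small $\delta\in(0,H/4)$. Choose $\kappa\in C^\infty(\T)$ with
$|\kappa|\le\delta$, $|\kappa'|\le1$, and $\kappa'(s)=-1$ exactly when $s=0$. For
small $\e>0$, let $k_0=H+(1-\e)\kappa$. Then $1+k_0'\ge\e$, with equality at $s=0$.
So \eqref{init} defines a smooth graph $z=h_0(x)$.

Put $\xi=x-z$ and $r=z-k_0(\xi)$. Then $\nabla r=(-k_0',1+k_0')$ is normal to the
surface, $|\nabla r|^2\ge\frac12$, and $\nabla\xi\cdot\nabla r=-1-2k_0'$. Define
\[
A(\xi)=-\delta\sin\xi,\qquad
B(\xi)=\frac{(1+2k_0')A'+g(k_0-\overline h)k_0'}{|\nabla r|^2}.
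\]
Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $[-1,1]$. For
$0<l<H/2$, set
\[
V_0=A(\xi)\chi(2r/H)+rB(\xi)\chi(r/l),\qquad u_0=V_0+g\Phi(x,0).
\]
Then $V_0$ vanishes near the bottom, and $(\nabla V_0+F)\cdot\nabla r=0$ on $r=0$.
So $u_0$ is smooth and satisfies the stress-free conditions. We have
$|B|\le C(g)\delta$. If $l$ is small, independently of $\e$, it follows that
$\|u_0\|_{C^1}\le C(g,H)\delta$. We fix $\delta$ so that the smallness condition of
the theorem holds. Proposition \ref{uniform} applies, with $K$ independent of $\e$.

\textbf{The slope blows up.}
At $t=0$,
\[
\partial_tX_s=-\delta\cos s+g(k_0-\overline h)(1+k_0').
\]
Since $\|X_t\|_{(1)}\le C$, there are $s_0,c>0$ and $T_2\in(0,T_1]$, independent of
small $\e$, such that
\[
\partial_tX_s\le-\delta/4\ \text{ for }|s|\le s_0,\qquad
X_s\ge c\ \text{ for }s_0\le|s|\le\pi,
\]
as long as $t\le T_2$ and $t<T^*$. Since $X_s(0,0)=\e$, \eqref{pos} forces
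$T^*\le4\e/\delta$ when $\e$ is small. Now (i) follows from Proposition
\ref{uniform}, together with $|Z-H|\le\delta+Ct$.

The curve $\gamma$ has a limit in $C^1$ at $t=T^*$, and the limit belongs to
$C^{1,1/2}$. If $\min X_s(\cdot,T^*)$ were positive, then $h$ and $u=V+g\Phi$ would
stay bounded in $C^{1,1/2}$, contradicting \eqref{blow}. So $X_s(s_*,T^*)=0$ for
some $|s_*|\le s_0$, and
\[
c(T^*-t)\le\min_sX_s(s,t)\le C(T^*-t).
\]
Since $h_x=1-(X_s-Z_s)/X_s$ and $\frac12\le X_s-Z_s\le\frac32$, this proves (ii).

\textbf{The interior singularity.}
Let $x_*=X(s_*,T^*)$. At time $T^*$, for $s$ near $s_*$,
\begin{equation}\label{cusp}
|X(s)-x_*|\le C|s-s_*|^{3/2},\qquad |Z(s)-Z(s_*)|\ge\tfrac14|s-s_*| .
\end{equation}
By \eqref{Veq}, $V_t-\Delta V$ is bounded. For fixed $z\in(0,H/2)$, the interior
$W^{2,1}_p$ estimates \cite{LSU} then show that $V_x(\cdot,z,t)$ is bounded in
$C^{3/4}$ for $T^*/2\le t<T^*$. Suppose that $u_{xx}(\cdot,z,t_j)$ is bounded near
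$x_*$ along a sequence $t_j\to T^*$. Then $g(h-\overline h)=u_x-V_x$ is bounded in
$C^{3/4}$ near $x_*$ along this sequence. In the limit,
$|Z(s)-Z(s_*)|\le C|X(s)-x_*|^{3/4}$, which contradicts \eqref{cusp}. This proves
(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Rescale as in \eqref{scaled}, and suppose that a classical solution exists on
$[0,\pi]$. Let $\tilde v=\mathsf u(z)e_1$, $q=v-\tilde v$, and
$\mathcal E=\frac12\la|q|^2\ra+\frac12g_n\overline{h^2}$. Lemma \ref{identity}
applies with $\Theta=\frac12|r-\tilde v|^2$, for either bottom condition, and gives
\[
\mathcal E'+\la|\nabla_Hv|^2\ra+\nu_n\la\partial_zv\cdot\partial_zq\ra
=-\la w\,\mathsf u'q_1\ra-f_n\la\tilde v^\perp\cdot q\ra .
\]
Since $\la\mathbf 1_{z\le2}w^2\ra\le C\la|\nabla_Hv|^2\ra$, Gronwall's inequality
yields, for large $n$,
\begin{equation}\label{rel3}
\sup_{t\le\pi}\la|q|^2\ra+\int_0^\pi\la\mathbf 1_{z\le2}w^2\ra\,dt
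\le C(\delta^2+g_n+\nu_n+|f_n|)\le C\delta^2 .
\end{equation}

Let $\psi\ge0$ be smooth and $2\pi$-periodic, supported where $\cos x_1<0$, with
$\psi(\pi)>0$. Let $\chi_-,\chi_+\ge0$ be smooth, with integral $1$, supported in
$(1,\frac98)$ and $(\frac54,\frac32)$ respectively. The functions
\[
\varphi_-=\psi(x_1)\chi_-(z),\qquad \varphi_+=\psi(x_1+\pi-t)\chi_+(z)
\]
are annihilated by $\partial_t+\tilde v\cdot\nabla_H$. By Lemma \ref{identity} and
\eqref{rel3}, $\la\varphi_\pm\ra$ change by at most $C\delta$ on $[0,\pi]$.
Initially, $\la\varphi_-\ra\le C\delta$ and $\la\varphi_+\ra\ge c-C\delta$. At
$t=\pi$ the two functions have the same horizontal factor, and
$\int_0^h\chi_+\,dz\le\int_0^h\chi_-\,dz$ for every value of $h$. Thus
$\la\varphi_+\ra\le\la\varphi_-\ra$ at $t=\pi$, which is impossible for small
$\delta$.
\end{proof}

\appendix
\section{Local existence of regular solutions}\label{app}

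\begin{proposition}\label{local}
Let $h_0\in C^{1,1/2}(\T)$ be positive, and let
$u_0\in C^{1,1/2}(\overline{\Omega_0})$ satisfy the stress-free conditions in
\eqref{2D}. Then there is a maximal regular solution with these data. Every maximal
regular solution with $T^*<\infty$ satisfies \eqref{blow}.
\end{proposition}

\begin{proof}
Take $\mu=\nu=1$. We denote by $C_0$ constants that depend only on $g$ and the data.
We identify $u$ with $\hat u(x,\sigma,t)=u(x,\sigma h,t)$, $0\le\sigma\le1$. Let
$\mathcal K$ be the set of pairs $(h,\hat u)$ on $[0,\mathcal T]$ that have the given
initial values and satisfy
\[
\|h_t\|_\infty+\sup_t\|h(t)\|_{C^{1,1/2}}\le R_1,\qquad \|\hat u\|_{(1)}\le R_2 .
\]
It is convex and compact in the uniform topology. If $\mathcal T$ is small in terms
of $R_1,R_2$, then $h,1/h,h_x,u,\nabla u$ are bounded by $C_0$ on $\mathcal K$.

Given $(h,\hat u)\in\mathcal K$, define $w,U,m,P$ as before. Let $M_0$ be a
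primitive of $m_0-\overline{m_0}$. We solve successively
\begin{align*}
&u^*_t-\Delta u^*=-uu_x-wu_z-gh_x\ \text{ in }\{0<z<h\},\quad
\partial_{\mathbf n}u^*=0,&&u^*(0)=u_0,\\
&M_t-M_{xx}=-Uh_x-P,&&M(0)=M_0,\\
&\vartheta_t+U\vartheta_x=UM_x-P,&&\vartheta(0)=h_0+M_0 .
\end{align*}
Put $h^*=\vartheta-M$ and $\hat u^*(x,\sigma,t)=u^*(x,\sigma h,t)$.

Lemma \ref{moving} with $j=0$ gives $\|\hat u^*\|_{(1)}\le C(C_0,R_1)$. Since
$M_0\in C^{2,1/2}$, the Schauder estimates \cite{LSU} give
$\|M_t\|_{(0)}+\|M_{xx}\|_{(0)}\le C(R_1,R_2)$. Hence
$|M_t|+|M_{xx}|\le C_0$ for small $\mathcal T$. The functions $U$ and $UM_x-P$ are
bounded in $L^\infty_tC^{1,1/2}_x$ by $C(R_1,R_2)$. The method of characteristics
then gives $\|\vartheta(t)\|_{C^{1,1/2}}+\|\vartheta_t\|_\infty\le C_0$ for small
$\mathcal T$. Choosing $R_1$, then $R_2$, then $\mathcal T$, we see that
$(h,\hat u)\mapsto(h^*,\hat u^*)$ maps $\mathcal K$ into itself.

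This map is continuous. Indeed, along a convergent sequence in $\mathcal K$ the first
spatial derivatives converge uniformly, and $h_t$ converges weakly-$*$. So every
limit point of the images solves the limiting linear problems, whose solutions are
unique. Schauder's theorem now gives a fixed point.

At the fixed point, the equations for $M$ and $\vartheta$ give $h_t=-M_{xx}$. The
interior Schauder estimates show that $u$ solves its equation classically. By
\eqref{meq}, the function $e=m-\overline{m_0}-M_x$ satisfies
\[
e_t=e_{xx}+Ue_x,\qquad e(0)=0 .
\]
So $e=0$. This yields $h_t+m_x=0$, which is the kinematic condition. A maximal
regular solution exists by Zorn's lemma.

Finally, suppose that $T^*<\infty$ and that \eqref{blow} fails. Then $h_t=-m_x$ is
bounded. By Lemma \ref{moving}, the solution is regular up to $T^*$. Its value at
$T^*$ is an admissible datum, and we continue from it. The joined function is a
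classical solution across $t=T^*$, by interior regularity. This contradicts
maximality.
\end{proof}

\end{document}
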